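# Partition functions of the Laughlin Coulomb gas with radially symmetric potentials

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the planar Coulomb gas at inverse temperature $\beta=6$. Its density is the squared modulus of the Laughlin wave function at filling $1/3$, and it is not known to be exactly solvable. For radially symmetric potentials with a disc droplet, we expand the log-partition function through the constant term. The expansion contains a perimeter term of order $\sqrt N$ and the universal term $-\frac1{12}\log N$ predicted by Jancovici, Manificat and Pisani. We also prove screening up to an almost microscopic distance from the edge. The starting point is the recently established spectral gap of Haldane's Hamiltonian. The logarithmic term comes from a differential equation for the moments of the edge density.

## 1. Introduction and main results

The Coulomb gas of $N$ particles in an external potential $Q$ has partition function
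$$Z_N^{(\beta)}=\int_{\mathbb C^N}\prod_{j<k}|z_j-z_k|^\beta\prod_{j=1}^Ne^{-\frac{\beta N}2Q(z_j)}\,dA(z_j),\qquad dA=\frac{d^2z}\pi. \tag{1.1}$$
For $\beta=2$ the gas is determinantal. For $\beta=6$ and $Q=|z|^2$, (1.1) is the squared norm of Laughlin's wave function [20]. This paper concerns the large-$N$ behavior of
$$\mathcal Z_N:=Z_N^{(6)}/N!.$$
We write $\Delta=\partial\bar\partial$. The equilibrium measure is $d\mu_Q=\mathbf 1_S\Delta Q\,dA$, where $S$ is the droplet. Its energy and entropy are
$$I_Q=\iint\log\frac1{|z-w|}\,d\mu_Q\,d\mu_Q+\int Q\,d\mu_Q,\qquad E_Q=\int\log\Delta Q\,d\mu_Q .$$

### 1.1. Summary of previous results

- **(Predictions)** Jancovici, Manificat and Pisani [17] predicted that in the fluid phase $\log(Z_N^{(\beta)}/N!)$ contains the term $-\frac{\chi}{12}\log N$, where $\chi$ is the Euler characteristic. Zabrodin and Wiegmann [29] proposed an expansion through the constant term. For $\beta\ne2$ a term of order $\sqrt N$ is also expected [9]. Téllez and Forrester [27] tested the logarithmic term at $\beta=4,6$ by exact computations for small $N$.
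- **(General $\beta$)** Leblé and Serfaty [21] obtained the expansion through order $N$. See [2, 26] for error bounds, and [4] for the existence of a fluid phase.
- **(The case $\beta=2$)** Byun, Kang and Seo [5] reached the constant term for radial potentials. Later work treats spectral gaps [1], point charges [6, 7] and closed surfaces [3].
- **(The Laughlin gap)** A uniform spectral gap for Haldane's parent Hamiltonian [15] at filling $1/3$ was proved in [24]; see also [14, 25].

We know of no published expansion beyond order $N$ at a fixed $\beta>2$.

### 1.2. Main results

Throughout, $Q(z)=q(|z|)$ is smooth and subharmonic in $\mathbb C$. We assume that $r_1q'(r_1)=2$ for some $r_1>0$ and that $\Delta Q>0$ on $\{|z|\le r_1\}$. This disc is then the droplet $S$, as in [5, Theorem 1.2].

**Theorem 1.1 (Large-$N$ expansion of the partition function at $\beta=6$).** *There are real constants $\mathsf c_1,\dots,\mathsf c_4$, independent of $Q$, such that as $N\to\infty$,*
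$$\begin{aligned}\log\mathcal Z_N={}&-3N^2I_Q+\frac12N\log N+\Big(\mathsf c_1+\frac12E_Q\Big)N+\mathsf c_2\,r_1\sqrt{\Delta Q(r_1)}\,\sqrt N\\&-\frac1{12}\log N+F_Q+\mathsf c_4+O\big(N^{-1/2}(\log N)^C\big),\end{aligned}$$
*where*
$$F_Q=\frac1{12}\log\frac1{r_1^2\Delta Q(r_1)}+\mathsf c_3\,r_1\frac{\partial_r\Delta Q(r_1)}{\Delta Q(r_1)}.$$

Let $\rho_k$ be the correlation functions with respect to $dA$. Put $\rho=\rho_1$ and $\rho_2^T=\rho_2-\rho\otimes\rho$.

**Theorem 1.2 (Screening up to the edge).** *There is $C>0$ such that the following holds with $\delta_N=N^{-1/2}(\log N)^C$. Uniformly for $|z|\le r_1-\delta_N$ and $|w-z|\ge\delta_N$,*
$$\rho(z)=N\Delta Q(z)-\tfrac16\Delta\log\Delta Q(z)+O\big(N^{-1}(\log N)^C\big),\qquad \rho_2^T(z,w)=O(N^{-\infty}).$$

Apart from standard analysis, the proofs use one external result. It is Theorem 1.1 of the preprint [24], together with the planar consequence proved there. Both are accompanied by a Lean formalization.

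**Theorem A ([24]).** *Consider the operator $\sum_{i<j}P_{ij}$ on the $k$-th exterior power of*

1. *the spin-$q/2$ representation of $SU(2)$, where $P_{ij}$ projects onto pair spin $q-1$; or*
2. *the Bargmann space, where $P_{ij}$ projects onto relative angular momentum one.*

*There is $q_0$ such that for all $k$ and all $q\ge q_0$, its spectrum lies in $\{0\}\cup[1/25,\infty)$.*

**Remark (Comparison with the determinantal case).** The terms $-\frac1{12}\log(Nr_1^2\Delta Q(r_1))$ are the same as those found at $\beta=2$ in [5]. The Dirichlet integral of $\log\Delta Q$, present at $\beta=2$, is absent here. This agrees with the prediction [10, 13] that its coefficient is proportional to $1-3(m-2)^2/m$, where $m=\beta/2$.

**Remark (What remains open).** We do not evaluate the constants $\mathsf c_j$, nor show that $\mathsf c_2\neq0$. The proof identifies $\mathsf c_2$ and $\mathsf c_3$ with multiples of the limiting second and third moments of the edge profile. Annular droplets and non-radial potentials are not covered, because (1.2) below uses both the symmetry and the absence of an inner edge.

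### 1.3. Outline of the proof

Let $\mathbb P$ be the law of the gas, and let $P$ be the orthogonal projection of $L^2(\mathbb P)$ onto symmetric holomorphic polynomials. These polynomials describe the zero modes of Haldane's Hamiltonian, which include the gapless edge excitations [28].

We first deduce from Theorem A that the form $\langle F,(1-P)G\rangle$ has short range. To do so, we map the system locally to the flat model by removing particles. We then sum the resulting local inequalities, in the spirit of Knabe [19]. Particle loss is also used to exploit Theorem A in [22] and in the companion paper to [24].

Rotation invariance gives the second ingredient:
$$\text{the range of $P$ has no negative angular momenta, and its parts of momentum $0$ and $1$ are spanned by $1$ and $\textstyle\sum_j z_j$.}\tag{1.2}$$
As a result, covariances of radial statistics agree to high accuracy with covariances in angular momentum one, up to a rank-one term. The latter covariances are computed by Ward identities for Möbius vector fields. This yields a differential equation in the perimeter of the droplet, whose solution contains the terms $\sqrt N$ and $\log N$. Finally, we compare different values of $N$ by inserting particles at the origin.

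**Plan of the paper.** Section 2 proves the short-range estimate. Sections 3 and 4 prove Theorems 1.2 and 1.1. Section 5 gives two examples.

## 2. A short-range estimate

### 2.1. Setting

A *system* is a pair $(W,N)$ such that $W-n\log(1+|z|^2)$ is smooth on the Riemann sphere for some integer $n\ge3N-1$. Its law $\mathbb P$ has density proportional to
$$\prod_{j<k}|z_j-z_k|^6\prod_je^{-W(z_j)}.$$
We denote the integral of this expression, divided by $N!$, by $\mathcal Z(W,N)$. The form $B\,dA$, where $B=\Delta W$, has mass $n$ and determines $W$ up to a constant. A system is *filled* if $n=3N-1$. Filled systems are covariant under Möbius maps acting on $B\,dA$.

Let $d$ be $\sqrt N$ times the spherical distance. Put $\lambda=(\log N)^2$ and $B^\circ=N^{-1}(1+|z|^2)^2B$. A system is *regular* if, for a fixed $C_*$,
$$C_*^{-1}\le B^\circ\le C_*,\qquad |B^\circ(x)-B^\circ(y)|\le \frac{C_*}{\log N}\quad\text{whenever } d(x,y)\le(\log N)^3 .$$
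These conditions are convex in $B$. A regular system is *smooth* on a region if all derivatives of $B^\circ$ are bounded there, uniformly in $N$. All systems below are regular, and constants depend only on these bounds.

A quantity is *negligible* if it is $O(N^{-j})$ for every $j$. We write $\approx$ for equality up to a negligible error, and $\tilde O$ for bounds up to a power of $\log N$. Put $X_f=\sum_jf(z_j)$ and $\operatorname{Cov}(F,G)=\mathbb EFG-\mathbb EF\,\mathbb EG$.

A symmetric function is *holomorphic off $A$* if it is holomorphic in each variable on $\hat{\mathbb C}\setminus A$. It is *supported in $A$* if it depends only on the particles in $A$. In that case both it and its conjugate are holomorphic off $A$.

Let $P$ be the orthogonal projection of $L^2(\mathbb P)$ onto the symmetric polynomials of degree at most $n-3N+1$ in each variable.

**Proposition 2.1.** *Fix $c>0$. Let $F,G$ be bounded symmetric functions, holomorphic off closed sets $A_1,A_2$ respectively, with $d(A_1,A_2)\ge c\lambda$. Then*
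$$\langle F,(1-P)G\rangle=O(N^{-\infty})\,\|F\|_2\|G\|_2 .$$

### 2.2. The Hamiltonian

Let $\mathcal H\subset L^2(e^{-W}dA)$ be the space of polynomials of degree at most $n-2$, and let $\Pi$ be the projection onto it. We view its elements as holomorphic one-forms with values in $\mathcal O(n)$. We may thus change the local coordinate and the gauge; a change of gauge adds a harmonic function to $W$.

The following is a form of the weighted Hörmander estimate, cf. [12, 16].

**Lemma 2.2.** *There is $c_0>0$ such that $\|e^{c_0d(\cdot,A)}(1-\Pi)f\|\le3\|f\|$ whenever $f$ is holomorphic off $A$. This also holds for Hilbert space valued $f$.*

*Proof.* Use $B\,dA$ as the metric, so that $\|\bar\partial^*\alpha\|\ge\|\alpha\|$. Then $(1-\Pi)f=\bar\partial^*\alpha$ with $\|\alpha\|\le\|f\|$. Put $\chi=e^{c_0d(\cdot,A)}-1$ and $v=[\bar\partial^*,\chi]\alpha$. Holomorphy gives
$$0=\operatorname{Re}\langle\bar\partial^*(\chi^2\alpha),\bar\partial^*\alpha\rangle=\|\bar\partial^*(\chi\alpha)\|^2-\|v\|^2 .$$
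For small $c_0$ it follows that $\|\chi\alpha\|\le\|v\|\le\frac12(\|\chi\alpha\|+\|\alpha\|)$. Hence $\|v\|\le\|f\|$ and $\|\chi\bar\partial^*\alpha\|\le2\|f\|$. ∎

On the fermionic Fock space over $\mathcal H$, let $a(f)$ be the annihilator of $f$. Let $a_x$ and $a_x'$ be the annihilators associated with the functionals $f\mapsto f(x)$ and $f\mapsto f'(x)$. Define
$$b_x=e^{-W(x)}B(x)^{-3/2}a'_xa_x,\qquad H_\omega=\int\omega(x)\,b_x^*b_x\,B\,dA(x),\qquad H=H_1 .$$
Changes of coordinate and gauge multiply $b_x$ by a phase. We consider $H_\omega$ on $\bigwedge^N\mathcal H$.

An antisymmetric polynomial is killed by every $b_x$ exactly when it vanishes to third order on the diagonals. Let $\Psi$ be the unit vector proportional to $\prod_{j<k}(z_j-z_k)^3$. Then the isometry $F\mapsto F\Psi$ identifies $P$ with the projection onto $\ker H$.

Around any point there are a coordinate and a gauge in which $B\asymp1$ and $W$ is bounded in $C^1$ on the unit disc. There the two functionals above are represented by $\Pi g$, with $g$ bounded and supported in that disc. Lemma 2.2 and the anticommutation relations therefore give
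$$\|b_x\|\le C,\qquad[b_x,b_y]=0,\qquad\|[b_x,b_y^*]\|\le Ce^{-c_0d(x,y)}. \tag{2.1}$$
Since $\rho_k=\|a_{x_1}\cdots a_{x_k}\Psi\|^2\prod_je^{-W(x_j)}$, we also obtain
$$\rho_k(x_1,\dots,x_k)\le C^k\prod_jB(x_j). \tag{2.2}$$

By Cauchy's estimates, the gradient of $\rho_k$ is bounded by a power of $N$. The same holds for higher derivatives where the system is smooth. It also holds for $\rho(x)\mathbb E[O\mid x]$, where we condition on a particle at $x$ and $O$ is bounded and supported away from $x$. Testing against bump functions of width $N^{-j}$, with $j$ arbitrary, thus converts negligible estimates for observables into pointwise ones. We use this without further comment.

### 2.3. Localization of the gap

Let $\epsilon>0$ be small, let $L$ be large depending on $\epsilon$, and put $s=\epsilon/L^2$. In this subsection $C$ is independent of $\epsilon$ and $L$. The symbol $e_N$ denotes quantities $O(e^{-c\lambda^2})$ whose constants may depend on both.

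Fix a point $y$. Rotate it to the origin and dilate so that $B(0)=1-2s$. On $D=\{|z|<\lambda\}$ we have $B=1-2s+O(1/\log N)$. Take the logarithmic potential of the error, subtracting from $\log|z-w|^2$ its first-order Taylor polynomial at $z=0$ when $|w|>1$. The result is $O(\log\lambda/\log N)(1+|z|^2)$. Hence for large $N$ there is a gauge in which $u:=|z|^2-W$ satisfies
$$s|z|^2\le u\le3s(1+|z|^2)\quad\text{on }D. \tag{2.3}$$
Put $\varphi_y=(1-C_1d(\cdot,y)/L)_+$ and $\chi_y=e^{-s\,d(\cdot,y)^2/C_1}$. We fix $C_1$ so that $\varphi_y$ is supported in $\{|z|\le L\}$ and $\chi_y\ge e^{-s|z|^2}$ on $D$.

**Lemma 2.3.** $H_{\varphi_y}\le C\epsilon^{-2}H_{\varphi_y}^2+C\epsilon^2H_{\chi_y}+e_N$.

*Proof.* **Step 1: the flat model.** Let $\mathcal H'\subset L^2(e^{-|z|^2}dA)$ be the Bargmann space, with projection $\Pi'$. Put
$$k_{j,x}(z)=(z-x)^je^{\bar xz-|x|^2/2}\quad(j=0,1),\qquad b'_x=a(k_{1,x})a(k_{0,x}),\qquad H'=\int b_x'^*b'_x\,dA(x).$$
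Each family $k_{j,x}$ resolves the identity. The operator $H'$ is half the planar operator of Theorem A.

The map $T:\mathcal H\to\mathcal H'$, $Tf=\Pi'(\mathbf 1_Df)$, is a contraction because $u\ge0$. Let $V$ be the second quantization of the isometry
$$J=T\oplus(1-T^*T)^{1/2}:\mathcal H\to\mathcal H'\oplus\mathcal H .$$
Thus $a(g)V=Va(J^*g)$ and $a(f)V^*=V^*a(Jf)$. On the enlarged Fock space, let $P'$ project onto $\ker H'$. For a unit vector $\psi$, put
$$\Phi=(1-P')V\psi,\qquad\psi_0=V^*P'V\psi=\psi-V^*\Phi .$$

We have $b'_xV=V\hat b_x$, where $\hat b_x=a(T^*k_{1,x})a(T^*k_{0,x})$. For $|x|\le\lambda/2$, the mean value property on the disc of radius $\lambda/2$ about $x$ gives
$$\hat b_x=e^{-u(x)}B(x)^{3/2}b_x+e_N. \tag{2.4}$$
For $|x|>\lambda/2$, (2.3) gives $\|\hat b_x\|\le Ce^{-cs|x|^2}$. Theorem A now yields
$$\|\Phi\|^2\le50\langle V\psi,H'V\psi\rangle\le C\langle\psi,H_{\chi_y}\psi\rangle+e_N. \tag{2.5}$$
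We shall show that
$$\langle\psi_0,H_{\varphi_y}\psi_0\rangle\le C\epsilon^2\|\Phi\|^2+e_N. \tag{2.6}$$
The lemma follows from (2.5), (2.6) and Young's inequality, since
$$\langle\psi,H_{\varphi_y}\psi\rangle\le\|H_{\varphi_y}\psi\|\,\|\Phi\|+\langle\psi,H_{\varphi_y}\psi\rangle^{1/2}\langle\psi_0,H_{\varphi_y}\psi_0\rangle^{1/2}.$$

**Step 2: reduction to one particle.** Write $JT^*k_{j,x}=k_{j,x}+v_j$. Then $J^*v_j=0$, so $a(v_j)V=0$. The $\mathcal H'$-component of $v_j$ is $-Ak_{j,x}$, where $A=1-TT^*$. Since $b'_xP'=0$,
$$\hat b_x\psi_0=V^*\big(a(k_{1,x}+v_1)a(v_0)-a(k_{0,x})a(v_1)\big)P'V\psi .$$
Annihilators of the second summand commute with $P'$. Annihilators of $\mathcal H'$ preserve $\ker H'$, so $[a(f),P']=-P'a(f)(1-P')$ for $f\in\mathcal H'$. Therefore $a(v_j)P'V\psi=P'a(Ak_{j,x})\Phi$, and
$$\|\hat b_x\psi_0\|\le\sum_{j=0,1}\|\mathcal K(Ak_{j,x})\|,\qquad\mathcal Kf:=P'a(f)\Phi. \tag{2.7}$$

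Write $\Phi=H'\Phi_1$ with $\Phi_1\perp\ker H'$. Then
$$\mathcal Kk_{0,x}=P'[a(k_{0,x}),H']\Phi_1=P'\int[a(k_{0,x}),b_w'^*]\,b'_w\Phi_1\,dA(w).$$
The last commutator has norm at most $Ce^{-|x-w|^2/4}$. By Schur's test and Theorem A,
$$\|\mathcal K\|_{\rm HS}^2=\int\|\mathcal Kk_{0,x}\|^2dA(x)\le C\langle\Phi_1,H'\Phi_1\rangle\le C\|\Phi\|^2. \tag{2.8}$$

**Step 3: $A$ is small near the origin.** Let $f=\int_{|x|\le L}g(x)k_{j,x}\,dA(x)$ with $\|g\|_{L^2(dA)}=1$. Then $\|f\|\le1$, and the norm of $f$ on $\{|z|>2L\}$ is at most $Ce^{-cL^2}\le\epsilon$.

Let $\eta$ be a cutoff equal to $1$ on $\{|z|\le2L\}$ and supported in $\{|z|\le3L\}$, where $u=O(\epsilon)$. Then
$$T^*f=\Pi(\mathbf 1_De^{-u}f)=\Pi(\eta f)+O(\epsilon)=\eta f+O(\epsilon),$$
the last step by Hörmander's estimate. Hence $TT^*f=f+O(\epsilon)$.

So the map $g\mapsto Af$ has norm $O(\epsilon)$. By (2.8), its composition with $\mathcal K$ has Hilbert–Schmidt norm at most $C\epsilon\|\Phi\|$. Together with (2.7) and (2.4), this proves (2.6). ∎

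**Lemma 2.4.** *There are $c>0$ and $0<c_1\le c_0/2$ such that, whenever $\log\omega$ is $c_1$-Lipschitz for $d$, some $\tilde\omega\asymp\omega$ satisfies*
$$\operatorname{Re}(H_{\tilde\omega}H)\ge cH_{\tilde\omega}-e_N\sup\omega. \tag{2.9}$$
*Moreover, the nonzero spectrum of $H$ is bounded below by $c/2$.*

*Proof.* Take $c_1=\sqrt s$, and let $dy$ be the area measure of $d$. Integrating Lemma 2.3 against $\omega(y)\,dy$ gives
$$L^2H_\omega\le C\epsilon^{-2}\int\omega(y)H_{\varphi_y}^2\,dy+C\epsilon L^2H_\omega+e_N\sup\omega .$$
Put $\tilde\omega=L^{-2}\int\omega(y)\varphi_y^2\,dy$. Then
$$L^2\operatorname{Re}(H_{\tilde\omega}H)-\int\omega(y)H_{\varphi_y}^2\,dy=\iint m(x,w)\,b_x^*b_xb_w^*b_w\;B\,dA(x)\,B\,dA(w),$$
where
$$0\le m(x,w)=\tfrac12\int\omega(y)\big(\varphi_y(x)-\varphi_y(w)\big)^2dy\le C\,d(x,w)^2\big(\omega(x)+\omega(w)\big).$$
We have $b_x^*b_xb_w^*b_w=(b_xb_w)^*(b_xb_w)+b_x^*[b_x,b_w^*]b_w$. By (2.1), the double integral is therefore at least $-CH_\omega$. Choosing first $\epsilon$ small and then $L$ large proves (2.9).

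For constant $\omega$, the weight $\tilde\omega$ is constant, so $H^2\ge cH-e_N$. Thus $H$ has no eigenvalue in $(2e_N/c,c/2)$. Join $B$ linearly to the round form of the same mass. By continuity, the number of eigenvalues below $c/2$ is constant along this path, and so is $\dim\ker H$.

At the round end, Schur's lemma shows that $H$ is a multiple of the spherical operator of Theorem A with $q=n-2$. Taking the trace on two particles shows that the factor is of order one. So the two numbers agree at that end, and hence everywhere. ∎

*Proof of Proposition 2.1.* Normalize $\|F\|_2=\|G\|_2=1$. Let $\Pi_j$ be $\Pi$ acting in $z_j$, and put $\mathbf\Pi=\Pi_1\cdots\Pi_N$. We have
$$1-\mathbf\Pi=\sum_j(1-\Pi_j)\Pi_1\cdots\Pi_{j-1}(1-\Pi_j).$$
Lemma 2.2 in the variable $z_j$ then gives $\langle F\Psi,(1-\mathbf\Pi)G\Psi\rangle\approx0$.

Suppose $d(x,A_1)\ge C$. Near $(x,x)$, the function $F\Psi$ is holomorphic in $(z_1,z_2)$ and vanishes to third order on the diagonal. It differs from $\Pi_1\Pi_2F\Psi$ by $(1-\Pi_2)F\Psi+(1-\Pi_1)\Pi_2F\Psi$. Lemma 2.2 and Cauchy's estimate give
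$$\|b_x\mathbf\Pi F\Psi\|\le CNe^{-c_0d(x,A_1)}. \tag{2.10}$$
This is trivial for the remaining $x$. The same bound holds for $G$ and $A_2$.

Put $v=(\mathbf\Pi-P)F\Psi$ and $\psi=H^{-1}v$, so that $\|\psi\|\le C$. Take $\omega=\exp(c_1\min\{d(\cdot,A_1),\lambda\})$. By (2.9), the Cauchy–Schwarz inequality and (2.10),
$$\langle\psi,H_\omega\psi\rangle\le C\langle v,H_\omega v\rangle+1\le N^C .$$
Consequently
$$|\langle v,\mathbf\Pi G\Psi\rangle|^2=|\langle\psi,H\mathbf\Pi G\Psi\rangle|^2\le\langle\psi,H_\omega\psi\rangle\,\langle\mathbf\Pi G\Psi,H_{1/\omega}\mathbf\Pi G\Psi\rangle\le N^Ce^{-c'\lambda}.\qquad∎$$

## 3. Proof of Theorem 1.2

Integration by parts gives the Ward identity
$$\mathbb E\sum_jv(z_j)\partial_jG=\mathbb E\Big[G\Big(X_{v\partial W-\partial v}-3\sum_{j<k}\frac{v(z_j)-v(z_k)}{z_j-z_k}\Big)\Big]. \tag{3.1}$$
Differentiating $\rho$ gives
$$3\int\frac{\rho(w)}{z-w}\,dA(w)=\partial W+\partial\log\rho-\frac{3\Theta}\rho,\qquad\Theta(z):=\int\frac{\rho_2^T(z,w)}{z-w}\,dA(w). \tag{3.2}$$
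All observables below are bounded by a power of $N$. We write $K=-B^{-1}\Delta\log B$ for the curvature of $B\,dA$.

### 3.1. Filled systems

For a filled system $P=\mathbb E$. Proposition 2.1 therefore gives
$$\operatorname{Cov}(O,G)\approx0\quad\text{if $G$ or $\bar G$ is holomorphic within distance $c\lambda$ of the support of }O. \tag{3.3}$$
In particular, truncated correlation functions of fixed order are negligible when their arguments span a distance at least $\lambda$.

**Lemma 3.1.** *Suppose two filled systems with the same $N$ have the same $B$ on a $d$-ball of radius $r+2\lambda$, where $r=\tilde O(1)$. Then their expectations of an observable supported in the concentric ball of radius $r$ agree up to a negligible error.*

*Proof.* Interpolate linearly. The derivative of $\mathbb EO$ is $-\operatorname{Cov}(O,X_{\dot W})$. Since $\dot W$ is harmonic on the larger ball, $\dot W=g+\bar g$, with $g$ polynomially bounded and holomorphic on the ball of radius $r+\lambda$. Now apply (3.3). ∎

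The next proof includes a rigorous version of the sum rules reviewed in [23] and of the computation behind the sixth-moment rule of [18].

**Proposition 3.2.** *In a filled system, at points of a bounded set near which it is smooth,*
$$\frac\rho B=\frac13+\frac K6+\tilde O(N^{-2}),\qquad\frac\Theta\rho=\frac12\partial\log B+\frac16\partial K+\tilde O(N^{-3/2}). \tag{3.4}$$
*Where $B$ is constant, rescale so that $B=1$. Then $\rho\approx\frac13$ and $\rho_2^T(z,w)\approx h(w-z)$. Here $h$ is radial, is supported in $\{|w|\le C\lambda\}$, and satisfies*
$$\int h\,dA\approx\int|w|^2h\,dA\approx-\tfrac13. \tag{3.5}$$

*Proof.* **Step 1: a flat reference.** Fix a smooth radial filled system with $B$ constant near $0$. Rescale so that $W=|z|^2$ there. By Lemma 3.1 and Möbius covariance, its correlations on $\{|z|\le C\lambda\}$ are translation invariant up to negligible errors. So $\rho\approx\rho_0$ and $\rho_2^T(z,w)\approx h(w-z)$. Put $\mu_j=\int|w|^jh\,dA$. Then $\mu_0\approx-\rho_0$, because the number of particles is fixed.

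For a polynomial $g(u,\bar u)$, let $D_g$ denote the derivative at $\varepsilon=0$ under $W\mapsto W-\varepsilon\zeta g$. Here $\zeta$ is a radial cutoff at a large multiple of $\lambda$, whose choice is immaterial by (3.3). Again by (3.3), $D_g\approx0$ for holomorphic $g$.

Let $v$ be a holomorphic polynomial and apply (3.1) to $\zeta v$. The bracket in (3.1) has mean zero, and all its terms except $X_{\zeta v\bar u}$ are holomorphic where $\zeta=1$. Hence
$$D_{v\bar u}\,\rho_k\approx-\sum_{j=1}^k\partial_j\big(v(z_j)\rho_k\big), \tag{3.6}$$
and likewise for $\rho_2^T$. Taking $k=1$ and $v=u$ gives $\mu_2\approx-\rho_0$.

**Step 2: linear response.** For a Möbius map $f$,
$$\frac{f'(z)}{f(z)-f(w)}=\frac1{z-w}+\frac{f''(z)}{2f'(z)}.$$
Since $\int\rho_2^T(z,w)\,dA(w)=-\rho(z)$, the expression $\Theta/\rho-\frac12\partial\log B$ transforms as a one-form. We may therefore work at $0$ in a Möbius coordinate with $B(0)=1$ and $\partial B(0)=0$.

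On $\{|z|\le C\lambda\}$ we have $B=1-\Delta g$. Up to $\tilde O(N^{-2})$, the function $g$ is a combination of monomials $z^a\bar z^b$ with $a,b\ge1$ and $a+b\in\{4,5\}$, and $g=\tilde O(N^{-1})$. The coefficients of $|z|^4$ and $z^3\bar z^2$ are $K/4$ and $\partial K/12$.

By Lemma 3.1, we may replace the system by the reference system perturbed by $-\zeta g$. By (2.2), the second-order remainder of this perturbation is $\tilde O(N^{-2})$. Rotation invariance of the reference leaves
$$\frac\rho B=\rho_0+\frac{\mu_4}4K+\tilde O(N^{-2}),\qquad\Theta(0)=\frac{\partial K}{12}\,D_{u^3\bar u^2}\Theta(0)+\tilde O(N^{-2}). \tag{3.7}$$

For the round system, $\rho/B=N/n$ and $K=2/n$, so $\rho_0=\frac13+o(1)$. In the reference system, $\Theta\approx0$ and $\partial\rho\approx0$ near $0$. Applying $\bar\partial$ to (3.2) in the weak sense then gives $\rho_0\approx\frac13$, which proves (3.5). Returning to the round system, we find $\mu_4=\frac23+\tilde O(N^{-1})$.

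**Step 3: the remaining coefficient.** Put $\Lambda_g(w)=D_g\rho_2^T(0,w)$. Translation invariance and symmetry give $\Lambda_g(-w)\approx\Lambda_{g(\cdot-w)}(w)$. Hence
$$2D_g\Theta(0)\approx\int\Lambda_{g(\cdot-w)-g}(w)\,\frac{dA(w)}w .$$
For $g=u^3\bar u^2$,
$$g(u-w)-g(u)=w(-3u^2+3uw-w^2)\bar u^2-2\bar w(u-w)^3\bar u+\bar w^2(u-w)^3 .$$
The last term is holomorphic in $u$ and does not contribute.

By (3.3), $\int w^k\Lambda_f\,dA\approx-\delta_{k0}D_f\rho(0)$ for $k\ge0$ and every polynomial $f$. So the first term contributes $3\mu_4$.

By (3.6), $\Lambda_{(u-w)^3\bar u}(w)\approx-3w^2h-w^3\partial h$. So the second term contributes $6\mu_2-4\mu_2$.

Thus $D_g\Theta(0)\approx\frac32\mu_4+\mu_2=\frac23+\tilde O(N^{-1})$. Insert this in (3.7) and undo the scaling, which multiplies one-forms by a factor of order $\sqrt N$. This gives (3.4). ∎

### 3.2. Radial systems

From now on systems are radial, so (1.2) applies.

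**Lemma 3.3.** *If $F,G$ are supported in rotation-invariant sets at distance at least $c\lambda$, then $\operatorname{Cov}(F,G)\approx0$.*

*Proof.* Write $G=G_{\le0}+G_{>0}$ according to angular momentum. Both parts have the same support as $G$. By (1.2),
$$\operatorname{Cov}(F,G)=\langle\bar F,(1-P)G_{\le0}\rangle+\overline{\langle F,(1-P)\overline{G_{>0}}\rangle}.$$
Apply Proposition 2.1, extended by density in $L^2$. ∎

To change the number of particles, we use a smooth radial probability density $\tau$ with radius comparable to $\sqrt{\log N/N}$ and height $O(N/\log N)$. Adding a bounded multiple of $\tau$ to $B$ preserves regularity.

Put $U=\tau*\log|\cdot|^2$ and $g_\tau=\log|z|^2-U$. Then $g_\tau\le0$, and $g_\tau$ vanishes outside the disc carrying $\tau$. By Jensen's inequality and (2.2),
$$N^{-C}\le\mathbb E\,e^{3X_{g_\tau}}\le\mathbb E\,e^{X_{g_\tau}}\le1. \tag{3.8}$$
The system $(W+3U,N+1)$, conditioned to have a particle at $0$, is the system $(W,N)$ reweighted by $e^{3X_{g_\tau}}$. If $\rho^+$ is the density of the former, then
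$$\mathcal Z(W+3U,N+1)\,\rho^+(0)=e^{-W(0)-3U(0)}\,\mathcal Z(W,N)\,\mathbb E\,e^{3X_{g_\tau}}. \tag{3.9}$$

**Lemma 3.4.** *Consider two radial systems with $N_1\asymp N_2$ that are smooth on $\{|z|\ge a/2\}$, where $a\asymp1$. Suppose they have the same $B$ on $\{|z|\le a\}$, with mass there at most $(3-c)\min N_i$. Then their expectations of an observable $O$ supported in $\{|z|\le a-c\}$ agree up to a negligible error.*

*Proof.* Let $\tau_\infty$ be the form $\tau\,dA$ moved to $\infty$ by inversion. Each of the following moves changes $\mathbb EO$ negligibly.

(a) Change $B$ linearly outside $\{|z|\le a-c/2\}$, keeping $n$ and $N$ fixed. Then $\dot W$ is constant on this disc, and Lemma 3.3 applies.

(b) Add $\tau_\infty$ to $B$, keeping $N$ fixed. This reweights the law by $e^{X_{g_\tau}}$ in the coordinate $1/z$. Use Lemma 3.3 and (3.8).

(c) Pass from a filled system $(B,N+1)$, smooth near $\infty$, to $(B-3\tau_\infty,N)$. Conditioning the first on a particle at $\infty$ has a negligible effect, by Lemma 3.3 and the lower bound on the density in (3.4). Reweighting the second as in (3.9) also has a negligible effect. The two resulting laws coincide.

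By the mass assumption, $B$ extends from $\{|z|\le a-c/2\}$ to regular radial forms of every integer mass between $3\min N_i-1$ and $CN$. These extensions can be chosen uniformly smooth on $\{|z|\ge a/2\}$. Moves (a) and (b) thus join each system to a filled one, and moves (a) and (c) join the two filled systems. This takes $O(N)$ moves. ∎

### 3.3. Systems with an edge

We now assume that the system is smooth and that $n\ge(3+c)N$. We write $z=e^{t/2+i\theta}$ and regard radial functions as functions of $t$. Primes denote $t$-derivatives. Thus $W''=e^tB$, and $\nu=e^t\rho$ is the density of particles in $t$.

The *edge* is the circle on which $W'=3N$. After a dilation it is $t=0$. The *depth* of a point is its signed $d$-distance from the edge, positive inside.

Since $\Psi$ has degree $3N-3$ in each variable,
$$\rho(z)\le\sum_{j\le3N-3}\frac{|z|^{2j}e^{-W(z)}}{\|z^j\|^2}. \tag{3.10}$$
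By convexity of $W$ in $t$, the density and its moments are negligible on $\{t\ge\lambda/\sqrt N\}$. Test functions of polynomial growth may therefore be cut off. We also allow the test function $1/z$, by cutting it off at $|z|=N^{-j}$ with $j$ arbitrary.

For real radial $f,g$, put
$$X_{f,k}=X_{fe^{ik\theta}},\qquad S_k(f,g)=\operatorname{Cov}(X_{f,-k},X_{g,k}),\qquad p_k=\sum_jz_j^k,\qquad\alpha(g)=\frac{\langle p_1,X_{g,1}\rangle}{\|p_1\|}.$$
By reflection symmetry, $\alpha$ is real and $S_k=S_{-k}$ is real and symmetric. Taking $v=z,z^2,1$ in (3.1) gives the exact identities
$$\begin{aligned}S_0(g,W')&=\textstyle\int g'\nu\,dt,\\ S_1\big(g,e^{t/2}(W'-3N+1)\big)&=\textstyle\int e^{t/2}(g'-\frac12g)\,\nu\,dt,\\ S_1(g,e^{-t/2}W')&=\textstyle\int e^{-t/2}(g'+\frac12g)\,\nu\,dt.\end{aligned} \tag{3.11}$$

**Lemma 3.5.** *Let $|f|,|g|\le1$ be supported in an annulus of bounded radius and $d$-width $\tilde O(1)$. Then $S_0(f,g)=\tilde O(\sqrt N)$ and $\alpha(g)=\tilde O(1)$. If the radius is also bounded below, then*
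$$S_0(f,g)=S_1(f,g)-\tfrac12\alpha(f)\alpha(g)+\tilde O(N^{-1/2}). \tag{3.12}$$

*Proof.* Put $\Gamma_k=\langle X_{f,k},(1-P)X_{g,k}\rangle$. By (1.2),
$$\Gamma_{-1}=S_1,\qquad\Gamma_0=S_0,\qquad\Gamma_1=S_1-\alpha(f)\alpha(g). \tag{3.13}$$
Let $m$ be the circumference of the annulus in the metric $d$, and cut the annulus into cells of diameter about $\lambda$. By Proposition 2.1, only $\tilde O(m)$ pairs of neighboring cells contribute to $\Gamma_k$. By (2.2), each pair contributes $\tilde O(1)$. This already suffices when $m=\tilde O(1)$.

Otherwise, in each pair replace $e^{ik\theta}$ by $e^{ik(\theta-\theta_0)}$ in both arguments, where $\theta_0$ is the angle of a point of one cell. The contribution is unchanged. It is now a smooth function of real $k$, whose $j$-th derivative is $\tilde O(m^{-j})$. Hence
$$\Gamma_0=\tilde O(m),\qquad\Gamma_1-\Gamma_{-1}=\tilde O(1),\qquad\Gamma_1+\Gamma_{-1}-2\Gamma_0=\tilde O(1/m).$$
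The claims follow from (3.13). ∎

The next lemma shows that the zero modes $p_k$ are correlated only with the edge.

**Lemma 3.6.** *There is $C_0$ such that, for each fixed $k\ge1$, we have $\mathbb E[Op_k]\approx0$ whenever $O$ is smooth, has polynomially bounded derivatives, and is supported at depth at least $(\log N)^{C_0}+3k\lambda$. For $k=1$, smoothness is not needed.*

*Proof.* Divide $\{|z|\le2\}$ into annuli $A_i$ of $d$-width $\lambda$, and put $\alpha_i=\sup\{|\alpha(g)|:|g|\le\mathbf 1_{A_i}\}$. By (3.13) and Proposition 2.1, $\alpha_i\alpha_j\approx0$ for $|i-j|\ge2$. So if $\alpha_{i_0}$ is maximal, then $\alpha_j\approx0$ unless $|j-i_0|\le1$. Also $\alpha_{i_0}=\tilde O(1)$ by Lemma 3.5.

Taking $g=e^{t/2}$ in (3.11) gives
$$\|p_1\|\,\alpha(e^{-t/2}W')=N,\qquad\alpha\big(e^{t/2}(W'-3N+1)\big)=0 .$$
The first identity yields $\|p_1\|^{-1}=\tilde O(1)$. Since $\|p_1\|=\alpha(e^{t/2})$, we also get $\alpha_{i_0}^{-1}=\tilde O(1)$. For $t_0$ in $A_{i_0}$, the second identity yields
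$$(W'(t_0)-3N+1)\,\|p_1\|=\tilde O(\sqrt N).$$
Thus $A_{i_0}$ lies within distance $(\log N)^{C_0}$ of the edge.

Choose $|g|\le\mathbf 1_{A_{i_0}}$ with $|\alpha(g)|\ge\alpha_{i_0}/2$. Lemma 3.3 and Proposition 2.1 give
$$\frac{\alpha(g)}{\|p_1\|}\,\mathbb E[Op_1]=\langle\bar O,X_{g,1}\rangle-\langle\bar O,(1-P)X_{g,1}\rangle\approx0 .$$
This is the case $k=1$.

For the induction step, put $Y=X_{z(W'-3N+1)}$ and $D=(\log N)^{C_0}+3k\lambda$. Let $O$ be supported at depth at least $D+3\lambda$. By (3.1) with $v=z^2$,
$$k\,\mathbb E[Op_{k+1}]=\mathbb E[OYp_k]-\mathbb E\Big[p_k\sum_jz_j^2\partial_jO\Big].$$
The last term is negligible by induction. Use a smooth radial cutoff to write $Y=Y_1+Y_2$, with $Y_1$ supported at depth at least $D$ and $Y_2$ at depth at most $D+\lambda$. Then $\mathbb E[OY_1p_k]\approx0$ by induction.

Finally, split $p_k=p^{\rm in}+p^{\rm out}$ at depth $D+2\lambda$. Lemma 3.3 gives
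$$\mathbb E[OY_2p_k]\approx\mathbb E[Op^{\rm in}]\,\mathbb EY_2+\mathbb EO\,\mathbb E[p^{\rm out}Y_2].$$
Both terms vanish by rotation invariance. ∎

**Proposition 3.7.** *Let $x$ have depth at least $(\log N)^{C_0+3}$. Then (3.4) holds at $x$, and $\rho_2^T(x,y)\approx0$ for $d(x,y)\ge\lambda$. If $\psi$ is smooth and supported at such depth, then*
$$\int\psi\Big(\rho-\frac B3+\frac16\Delta\log B\Big)dA=\tilde O(N^{-3/2})\int\big(|\nabla\psi|+|\Delta\psi|\big)\,dA. \tag{3.14}$$

*Proof.* By Lemma 3.3, we need only consider $y$ within distance $\lambda$ of the circle through $x$. We show that $\rho(x)$, $\rho(y)$ and $\rho_2(x,y)$ agree, up to negligible errors, with those of a smooth filled system having the same $B$ near $x$. For $|x|\le\frac12$ this is Lemma 3.4.

For $|x|>\frac12$, deform $B$ linearly through smooth radial systems by transferring mass $cN$ from $\{|z|<\frac14\}$ to $\{|z|>2\}$. The edge moves outward, and Lemma 3.4 applies at the end of the path. Near $x$ and $y$ we have $\dot W=-cN\log|z|^2+\text{const}$. It remains to show that $\operatorname{Cov}(O,X_{\dot W})\approx0$ along the path, for real smooth $O$ with polynomially bounded derivatives, supported within $d$-distance $1$ of $\{x,y\}$.

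Choose a branch of $\log z$ whose cut stays a fixed Euclidean distance from $x$ and $y$. For any fixed $k$, Hermite interpolation gives a polynomial $\sigma$ of degree less than $2k$, with coefficients $O(N)$, such that
$$\dot W-\sigma-\bar\sigma=\tilde O(N^{1-k/2})$$
within $d$-distance $2\lambda$ of $\{x,y\}$. By (1.2) and Proposition 2.1,
$$\operatorname{Cov}(O,X_{\dot W})=\langle O,(1-P)X_{\dot W}\rangle=\big\langle O,(1-P)(X_\sigma+\overline{X_\sigma})\big\rangle+\tilde O(N^{2-k/2})\|O\|_2 .$$
Now $(1-P)X_\sigma=0$. Moreover $\langle O,(1-P)\overline{X_\sigma}\rangle=\operatorname{Cov}(O,\overline{X_\sigma})\approx0$ by Lemma 3.6. As $k$ is arbitrary, the comparison follows. The first two assertions now follow from (3.3) and Proposition 3.2.

Insert (3.4) in (3.2). The terms $\frac12\partial K$ cancel, leaving
$$3\int\frac{\rho(w)}{z-w}\,dA(w)=\partial W-\tfrac12\partial\log B+\partial e_1+e_2,\qquad e_1,e_2=\tilde O(N^{-3/2}).$$
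Integrating against $\bar\partial\psi$ gives (3.14). ∎

*Proof of Theorem 1.2.* Dilate so that $r_1=1$. Modify $Q$ outside a small neighborhood of $S$ so that $W=3NQ$ defines a smooth radial system with $n=6N$. The bound (3.10) holds for both potentials. Hence their laws are exponentially close in total variation, and the ratio of their partition functions is $1+O(e^{-cN})$. Now apply Proposition 3.7 with $B=3N\Delta Q$. ∎

## 4. Proof of Theorem 1.1

For a radial system with edge $\partial S=\{t=0\}$, define
$$I(W)=\int_SWB\,dA-\iint_{S^2}\log|z-w|\,B(z)B(w)\,dA(z)\,dA(w),$$
$$\mathcal R=\log\mathcal Z(W,N)+\frac13I(W)-\frac16\int_SB\log B\,dA .$$
We also put
$$\ell^2=W''(0),\qquad\varkappa=W'''(0)/W''(0).$$
For $W=3NQ$ these quantities are
$$\mathcal R=\log\mathcal Z_N+3N^2I_Q-\frac N2(\log3N+E_Q),\qquad\ell^2=3Nr_1^2\Delta Q(r_1),\qquad\varkappa=1+\frac{r_1\partial_r\Delta Q(r_1)}{2\Delta Q(r_1)}.$$
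They are unchanged by dilations and by adding constants to $Q$. Theorem 1.1 is thus equivalent to the existence of universal constants such that
$$\mathcal R=\mathsf a\,\ell+\mathsf b\,\varkappa-\tfrac16\log\ell+\mathsf c\,N+\mathsf c'+\tilde O(N^{-1/2}). \tag{4.1}$$

Let $\mathcal Q$ be the convex set of radial potentials that define smooth systems with $n=6N$ and satisfy $Q=0$, $Q'=1$ at $t=0$. As in the proof of Theorem 1.2, we may assume $Q\in\mathcal Q$.

### 4.1. Moments of the edge density

Put $\delta=N^{-1/2}(\log N)^{C_0+4}$. Let $\eta(t)$ be a cutoff at scale $\delta$, equal to $1$ on $[-\delta,\delta]$ and supported in $[-2\delta,2\delta]$. Define
$$\nu_e=\nu-\tfrac13W''\mathbf 1_{t<0},\qquad m_j=\int t^j\eta\,\nu_e\,dt .$$
By (2.2), $m_j=\tilde O(\ell^{1-j})$. By Proposition 3.7 and (3.10),
$$\nu_e=O(1)\quad\text{on the support of }\eta'. \tag{4.2}$$

**Lemma 4.1.** *We have $m_1=-\frac16+\tilde O(\ell^{-1})$. Along any fixed smooth path in $\mathcal Q$,*
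$$\dot{\mathcal R}=-\tfrac12m_2\dot W''(0)-\tfrac16m_3\dot W'''(0)+\tilde O(\ell^{-1}). \tag{4.3}$$

*Proof.* Let $\phi/N$ be a smooth radial function on the sphere that vanishes at $t=0$. Apply (3.14) to $\psi=\phi(1-\eta)\mathbf 1_{t<0}$, for which the integral on the right of (3.14) is $O(N)$. Apply Taylor's formula to $\phi$ on the support of $\eta$. This gives
$$\int\phi\,\nu\,dt=\int_S\phi\Big(\frac B3-\frac16\Delta\log B\Big)dA+\sum_{j=1}^3\frac{\phi^{(j)}(0)}{j!}m_j+\tilde O\Big(\frac1\ell+\frac{|\phi'(0)|}{\ell^2}\Big). \tag{4.4}$$

Along a path in $\mathcal Q$ we have $\dot W(0)=\dot W'(0)=0$. Therefore the derivatives of $\log\mathcal Z$, $I(W)$ and $\int_SB\log B\,dA$ are, respectively,
$$-\int\dot W\nu\,dt,\qquad\int_S\dot WB\,dA,\qquad\int_S\dot W\Delta\log B\,dA .$$
So (4.3) is (4.4) with $\phi=\dot W$.

Next take $\phi=W'-3N$. By (3.1) with $v=z$ and $G=1$, the left side of (4.4) equals $-\frac32N^2-\frac12N$. The integral on the right is
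$$\int_{-\infty}^0(W'-3N)\Big(\frac{W''}3-\frac{(\log W'')''}6\Big)dt=-\frac32N^2-\frac N2+\frac{\ell^2}6 .$$
Hence $\ell^2m_1=-\ell^2/6+\tilde O(\ell)$. ∎

### 4.2. Dependence on the perimeter

Fix a smooth family in $\mathcal Q$, parametrized by $\ell/\sqrt N\in(0,\infty)$, with the following two properties:

- $B$ is constant near $z=0$;
- $W=3Nt+\frac12\ell^2t^2$ near $t=0$.

We call these potentials *cylindrical*. They have $\varkappa=0$.

**Lemma 4.2.** *Along the cylindrical family, locally uniformly in $\ell/\sqrt N$,*
$$\partial_\ell(\ell m_2)=-\frac1{6\ell^2}+\tilde O(\ell^{-3}),\qquad\partial_\ell(\ell^2m_3)=\tilde O(\ell^{-2}).$$

*Proof.* Put $\xi=2\sinh(t/2)$ and $f=\xi\,(W'-3N+1)$. Subtracting the last two identities in (3.11) gives
$$S_1(g,f)=\int(\xi g'-\xi'g)\,\nu\,dt+(3N-1)\,S_1(g,e^{-t/2}). \tag{4.5}$$
By (1.2), $S_1(g,e^{-t/2})=\langle X_{g,-1},(1-P)X_{1/z}\rangle$. Since $X_{1/z}$ is holomorphic off the origin, this is negligible if $g$ vanishes within $d$-distance $\lambda$ of the origin.

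**Step 1: the rank-one term.** By the last observation, $S_1(e^{t/2},e^{-t/2})$ can be computed near the origin, where $B$ is constant. Rescale so that $B=1$ there. Lemmas 3.3 and 3.4, together with (3.5), give
$$\begin{aligned}S_1(e^{t/2},e^{-t/2})&\approx\int_{|z|\le C\lambda}z\Big(\frac1{3z}+\int\frac{h(w-z)}w\,dA(w)\Big)dA(z)\\&\approx-\iint_{|u|>|z|}h(u)\,dA(u)\,dA(z)\approx\frac13 .\end{aligned}$$
Taking $g=e^{t/2}$ in (4.5), we get
$$\|p_1\|\,\alpha(f)\approx-N+\frac{3N-1}3=-\frac13 .$$
By Lemma 3.6 and (3.10), $\alpha(g)\approx\alpha(\eta g)$ for each $g$ considered here. Lemma 3.5 then gives $\alpha(\xi)=\tilde O(\ell^{-1})$. Since $\|p_1\|^2\approx\frac13+\|p_1\|\alpha(\xi)$, we conclude that
$$\alpha(f)^2=\tfrac13+\tilde O(\ell^{-1}). \tag{4.6}$$

**Step 2: the differential equation.** Let $g=t^j\eta$ with $j\in\{2,3\}$. By Lemma 3.3, the second argument of $S_0(g,\cdot)$ and $S_1(g,\cdot)$ may be restricted to $|t|\le3\delta$. On that interval,
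$$\ell\partial_\ell W=\ell^2t^2=f-\ell^{-2}(W'-3N)+\tilde O(\ell^{-2}).$$
We have $\ell\partial_\ell\int g\nu\,dt=-S_0(g,\ell\partial_\ell W)$. Apply Lemma 3.5, (4.5), the first identity in (3.11), and $\xi=t+O(t^3)$. The result is
$$\ell\partial_\ell\int g\nu\,dt=-\int(tg'-g)\,\nu\,dt+\ell^{-2}\int g'\nu\,dt+\tfrac12\alpha(g)\alpha(f)+\tilde O(\ell^{-j-1}).$$

Now substitute $\nu=\frac13\ell^2\mathbf 1_{t<0}+\nu_e$. The step function contributes $\frac23\ell^2\int_{-\infty}^0g\,dt$ to each side. By (4.2), the remaining terms that contain $\eta'$ are absorbed by the error. Hence
$$\ell\partial_\ell m_j=-(j-1)m_j+j\ell^{-2}m_{j-1}+\tfrac12\alpha(t^j\eta)\alpha(f)+\tilde O(\ell^{-j-1}).$$

For $j=3$, all terms after the first are $\tilde O(\ell^{-3})$. This gives the second claim.

For $j=2$, Lemma 3.5 gives $\alpha(t^2\eta)=\ell^{-2}\alpha(f)+\tilde O(\ell^{-3})$. By Lemma 4.1 and (4.6),
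$$\ell\partial_\ell m_2+m_2=\ell^{-2}\Big(2m_1+\frac12\alpha(f)^2\Big)+\tilde O(\ell^{-3})=-\frac1{6\ell^2}+\tilde O(\ell^{-3}).\qquad∎$$

**Lemma 4.3.** *There are sequences $\mathsf a_N,\mathsf b_N,\mathsf r_N$ such that, uniformly for $Q$ in compact subsets of $\mathcal Q$,*
$$\mathcal R=\mathsf a_N\ell+\mathsf b_N\varkappa-\tfrac16\log\ell+\mathsf r_N+\tilde O(N^{-1/2}). \tag{4.7}$$

*Proof.* Integrate Lemma 4.2 from $\ell=\sqrt N$. For cylindrical potentials this gives
$$\ell m_2=-\mathsf a_N+\frac1{6\ell}+\tilde O(\ell^{-2}),\qquad\ell^2m_3=-6\mathsf b_N+\tilde O(\ell^{-1}).$$
By (4.3), $\partial_\ell\mathcal R=-\ell m_2+\tilde O(\ell^{-2})$. This proves (4.7) for cylindrical potentials.

Join a general $Q$ linearly to the cylindrical potential with the same $\ell$. Along this path $\dot W=O(N|t|^3)$ near $t=0$. By Lemmas 3.3 and 3.5,
$$\dot m_3=-S_0(t^3\eta,\dot W)-\frac13\int_{-\infty}^0t^3\eta\,\dot W''\,dt=\tilde O(\ell^{-3}).$$
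So the formula for $\ell^2m_3$ persists along the path. Then (4.3) reads $\dot{\mathcal R}=\mathsf b_N\dot\varkappa+\tilde O(\ell^{-1})$. ∎

### 4.3. Dependence on the number of particles

**Lemma 4.4.** *Fix $A\ge1$. For $N,N'\in[M/A,AM]$,*
$$\mathsf a_{N+M}-\mathsf a_N=\tilde O(M^{-1}),\qquad\mathsf b_{N+M}-\mathsf b_N=\tilde O(M^{-1/2}),$$
$$\mathsf r_{N+M}-\mathsf r_N=\mathsf r_{N'+M}-\mathsf r_{N'}+\tilde O(M^{-1/2}).$$

*Proof.* Consider systems coming from $\mathcal Q$ with $B=M/A$ on $\{|z|\le\frac12\}$. We can prescribe $\ell/\sqrt M$ and $\varkappa$ freely in compact ranges while staying in a compact subset of $\mathcal Q$.

Fix a smooth radial probability density $\phi$ supported in $\{|z|<\frac14\}$. The systems $(B+3j\phi,N+j)$, $0\le j\le M$, all have the same edge, the same $\ell$ and the same $\varkappa$. We claim that, up to a negligible error, the increment of $\mathcal R$ from $j$ to $j+1$ depends neither on $N$ nor on the values of $B$ in $\{|z|>\frac12\}$.

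We make the step in two stages, using one bump $\tau$ for all $N$ in the range. First add $3(\phi-\tau)$ linearly, keeping the number of particles fixed. We can take $\dot W$ supported in $\{|z|\le\frac14\}$, and then
$$\dot{\mathcal R}=\int\dot W\Big(\frac B3-\rho\Big)dA-\frac16\int\dot B\log B\,dA .$$
By Lemma 3.4, this has the claimed property.

Next pass from the resulting potential $W$ to $W+3U$ and add one particle. Direct expansion gives
$$I(W+3U)-I(W)=3\int W\tau\,dA+\frac92\int U\tau\,dA .$$
By (3.9), with $B^+=B+3\tau$, the increment of $\mathcal R$ is
$$\log\frac{\mathbb E\,e^{3X_{g_\tau}}}{\rho^+(0)}+\int\Big(W-W|_{z=0}+\frac32U\Big)\tau\,dA-3U|_{z=0}-\frac16\int\big(B^+\log B^+-B\log B\big)\,dA .$$
The last three terms depend only on $B$ near the origin. In the first term, the numerator and denominator are at least $N^{-C}$, by (3.8) and Proposition 3.7. So Lemma 3.4 applies to their logarithms. This proves the claim.

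Sum over $j$ and use (4.7). There is a number $\mathsf d$, independent of $N$, $\ell$ and $\varkappa$, such that
$$(\mathsf a_{N+M}-\mathsf a_N)\,\ell+(\mathsf b_{N+M}-\mathsf b_N)\,\varkappa+\mathsf r_{N+M}-\mathsf r_N=\mathsf d+\tilde O(M^{-1/2}).$$
Varying $\ell$, then $\varkappa$, then $N$ proves the lemma. ∎

*Proof of Theorem 1.1.* Suppose a sequence satisfies $x_{N'}-x_N=\tilde O(N^{-a})$ for $2N\le N'\le4N$, where $a>0$. Dyadic summation shows that it converges with error $\tilde O(N^{-a})$. By Lemma 4.4, therefore,
$$\mathsf a_N=\mathsf a+\tilde O(N^{-1}),\qquad\mathsf b_N=\mathsf b+\tilde O(N^{-1/2}).$$

Put $\mathsf d(M)=\mathsf r_{2M}-\mathsf r_M$. Whenever $N\asymp M\asymp M'$, Lemma 4.4 gives
$$\mathsf r_{N+M}-\mathsf r_N=\mathsf d(M)+\tilde O(M^{-1/2}),\qquad\mathsf d(M+M')=\mathsf d(M)+\mathsf d(M')+\tilde O(M^{-1/2}).$$
It follows that $\lim_j2^{-j}\mathsf d(2^jM)$ exists and differs from $\mathsf d(M)$ by $\tilde O(M^{-1/2})$. This limit is additive in $M$, so it equals $\mathsf cM$ for some constant $\mathsf c$.

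The first observation, applied to $\mathsf r_N-\mathsf cN$, now gives $\mathsf r_N=\mathsf cN+\mathsf c'+\tilde O(N^{-1/2})$. Inserting these three estimates in (4.7) proves (4.1), and hence the theorem. ∎

## 5. Examples: Laughlin's wave function and spherical caps

### 5.1. Laughlin's wave function

For $Q=|z|^2$ we have $r_1=1$, $I_Q=\frac34$ and $E_Q=F_Q=0$. After rescaling by $\sqrt{3N}$, Theorem 1.1 gives the normalization of the planar Laughlin state:
$$\begin{aligned}&\log\frac1{N!}\int_{\mathbb C^N}\prod_{j<k}|z_j-z_k|^6\prod_je^{-|z_j|^2}dA(z_j)\\&\qquad=\frac32N^2\log(3N)-\frac94N^2+\Big(\mathsf c_1-\frac{\log3}2\Big)N+\mathsf c_2\sqrt N-\frac1{12}\log N+\mathsf c_4+\tilde O(N^{-1/2}).\end{aligned}$$

### 5.2. Spherical caps

Let $Q=(1+a)\log(1+|z|^2/a)$ with $a>0$. This describes a gas on the sphere with a macroscopic charge at one pole. Here $r_1=1$ and $\Delta Q=a(1+a)/(a+|z|^2)^2$. The terms of $\log\mathcal Z_N$ below order $N$ are
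$$\mathsf c_2\sqrt{\frac{aN}{1+a}}-\frac1{12}\log\frac{aN}{1+a}-\frac{4\mathsf c_3}{1+a}+\mathsf c_4+\tilde O(N^{-1/2}).$$
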